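\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{lem}{Lemma}
\newtheorem{theo}{Theorem}
\numberwithin{equation}{section}

\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Di}{\mathcal{E}}
\newcommand{\de}{\mathsf{e}}
\newcommand{\dw}{\mathsf{w}}
\newcommand{\dn}{\mathsf{n}}
\newcommand{\ds}{\mathsf{s}}

\begin{document}

\title[Flips of monotone triangles]{Flips of monotone triangles --
diffusive relaxation for every bottom row}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the random walk on monotone triangles with prescribed bottom row, which
changes one entry by $\pm1$ at a time, has relaxation time at most $L^2$ times a power of
$\log L$, where $L$ is the width of the bottom row. For $n\times n$ alternating sign
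matrices we also prove a lower bound and obtain that the relaxation time is $n^{2+o(1)}$.
The upper bound is a special case of a Poincar\'e inequality for square ice that holds for
every domain, every boundary condition and every floor and ceiling.
\end{abstract}

\maketitle

\section{Introduction}

A {\it monotone triangle} with $n$ rows is an array $(a_{i,j})_{1\le j\le i\le n}$ of
integers whose rows increase strictly and interlace, that is $a_{i,j}<a_{i,j+1}$ and
$a_{i+1,j}\le a_{i,j}\le a_{i+1,j+1}$. An example is
\begin{center}
\begin{tabular}{ccccccc}
 & & & $3$ & & & \\
 & & $2$ & & $5$ & & \\
 & $1$ & & $4$ & & $6$ & \\
$1$ & & $2$ & & $5$ & & $7$
\end{tabular}.
\end{center}
Those with bottom row $(1,2,\ldots,n)$ encode the $n\times n$ alternating sign matrices or,
equivalently, square ice with domain wall boundary conditions. For a general bottom row
$(k_1,\ldots,k_n)$ they are counted by Fischer's operator formula \cite{fischer1,fischer2}
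$$
\prod_{1\le s<t\le n}(\operatorname{id}-E_{k_s}+E_{k_s}E_{k_t})
\prod_{1\le i<j\le n}\frac{k_j-k_i}{j-i},
$$
in which $E_x$ replaces $x$ by $x+1$. It is much harder to say what a typical monotone
triangle looks like. Even for alternating sign matrices the limit shape has been found only
very recently \cite{bufetov}.

\medskip

The standard way to produce a typical triangle is by {\it flips}. A flip changes one entry
above the bottom row by $\pm1$ so that the result is again a monotone triangle. The
{\it flip dynamics} (or Glauber dynamics) performs each possible flip at rate $1$, and it
converges to the uniform distribution on the set $\Omega$ of all triangles with the given
bottom row. Its {\it relaxation time} $\trel$, the inverse of the spectral gap, is the
smallest number such that
\begin{equation}
\label{poincare}
\Var f\le\trel\,\Di(f),\qquad
\Di(f)=\frac1{|\Omega|}\sum_{\{h,h'\}}\bigl(f(h')-f(h)\bigr)^2,
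\end{equation}
for all $f:\Omega\to\mathbb R$, where the sum is over all pairs that differ by a flip.

\medskip

For height models of this kind in a domain of diameter $L$, the relaxation time is predicted
to be of order $L^2$, see \cite{henley1,henley2} and \cite[Section~1.3]{aggarwal}. Luby,
Randall and Sinclair \cite{lrs} proved a polynomial bound for a non-local dynamics on
square ice. Randall and Tetali \cite{randall} transferred it to flips, and Goldberg, Martin
and Paterson \cite{goldberg} treated free boundary conditions. The exponents obtained in
this way are far from $2$. More is known for lozenge tilings, where Wilson \cite{wilson}
found an eigenfunction of the non-local dynamics. For these, flips mix in time
$L^{2+o(1)}$ if the limit shape is smooth and has no frozen regions \cite{cmt,laslier} and,
by a recent theorem of Aggarwal and Toninelli \cite{aggarwal}, in the hexagon. The proofs
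depend on Wilson's eigenfunction and on precise information on the dimer model.

\medskip

The purpose of this article is to establish the predicted exponent for monotone triangles.
Our first result is an upper bound that needs no assumption on the bottom row. Throughout,
$C,C_1,\ldots$ and $c_0,c_1,\ldots$ are positive absolute constants, and $C$ may change from
line to line.

\begin{theo}
\label{triangles}
Let $n\ge2$, $k_1<k_2<\cdots<k_n$ and $L=k_n-k_1+1$. The flip dynamics on monotone triangles
with bottom row $(k_1,\ldots,k_n)$ satisfies
$$\trel\le C\,L^2(\log L)^{13}.$$
\end{theo}

The second result shows that, for alternating sign matrices, only the power of the logarithm
can be improved.

\begin{theo}
\label{asm}
For $n\ge2$, the flip dynamics on $n\times n$ alternating sign matrices satisfies
$$c_0\,\frac{n^2}{(\log n)^2}\le\trel\le C\,n^2(\log n)^{13}.$$
\end{theo}

These theorems concern the spectral gap. The mixing time from the worst initial state is
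also expected to be at most $L^{2+o(1)}$. We do not prove this; Theorem~\ref{triangles}
gives the bound $CnL^3(\log L)^{13}$.

\medskip

The main difficulty is caused by the frozen regions. The dynamics of \cite{lrs} moves whole
``towers'' at once, and near a frozen region towers may be so long that simulating them by
flips costs a power of $L$. Our proof rests on two observations. Towers have four possible
directions, and any one of them can be left out without losing the conservation law behind
\cite{lrs}. Moreover, at any given place essentially only one direction can carry long
towers. We prove an inequality for each of the four reduced dynamics and use each of them
where its towers are short.

\medskip

The paper is organized as follows. In Section~\ref{master} we introduce height functions and
towers and state a master theorem for square ice with arbitrary boundary conditions. In
Section~\ref{upper} we deduce Theorem~\ref{triangles}, and in Section~\ref{lower} we prove
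the lower bound in Theorem~\ref{asm}. Section~\ref{proof} contains the proof of the master
theorem, and Section~\ref{future} lists some open problems.

\section{Towers and the master theorem}
\label{master}

A {\it height function} is a map $h:\mathbb Z^2\to\mathbb Z$ with
$h(x,y)\equiv x+y\pmod 2$ whose values at neighbouring sites differ by $1$. A {\it cube} is
a triple $(x,y,z)\in\mathbb Z^3$ with odd sum; it has {\it site} $(x,y)$ and {\it level} $z$.
The four {\it directions} are
$$
\de=(1,0,1),\qquad \dw=(-1,0,1),\qquad \dn=(0,1,1),\qquad \ds=(0,-1,1),
$$
and we order the cubes by letting $c+u$ cover $c$ for each direction $u$. We identify $h$
with the order ideal of all cubes $(x,y,z)$ with $z<h(x,y)$.

\medskip

An {\it interval of width $L$} is a set $\Omega=\{h: h^-\subseteq h\subseteq h^+\}$, where
$h^-\subseteq h^+$ are height functions that agree outside a square of $L\times L$ sites. The
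cubes of $h^+\setminus h^-$ are {\it free}; there are at most $L^3$ of them. A {\it flip} is
a pair of elements of $\Omega$ that differ by one cube. There are at most $L^2|\Omega|$ flips.
Expectations refer to the uniform distribution on $\Omega$, and $\trel$ is defined by
\eqref{poincare}.

\begin{theo}
\label{main}
Every interval of width $L\ge2$ satisfies $\trel\le C\,L^2(\log L)^{13}$.
\end{theo}

We will use two consequences of the four functions theorem \cite{ahlswede}. The {\it FKG
inequality} states that increasing functions on an interval have non-negative covariance.
{\it Holley's inequality} concerns non-empty finite sets $\Omega',\Omega''$ of height
functions with $h'\cap h''\in\Omega'$ and $h'\cup h''\in\Omega''$ for all $h'\in\Omega'$,
$h''\in\Omega''$. It states that the average of an increasing function over $\Omega'$ is at
most its average over $\Omega''$.

\medskip

A {\it $u$--tower} is a set $T=\{c,c+u,\ldots,c+(k-1)u\}$ of free cubes, with {\it bottom} $c$
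and {\it top} $c+(k-1)u$. It is {\it proper} if $k\ge2$; a single cube is a $u$--tower for all
four $u$. A {\it move} $m$ consists of a start $h\in\Omega$ and a tower $T$ disjoint from $h$
such that the end $h'=h\cup T$ lies in $\Omega$. We write $\nabla_mf=f(h')-f(h)$. Flips are the
moves with $|T|=1$. Every move is a sequence of $|T|$ flips, and we write $e\in m$ if the flip
$e$ is one of them. Note that $m$ is determined by $T$ and any $e\in m$.

\medskip

Moves can be recognized locally \cite{lrs}. Suppose that the eastern neighbour of a site $v$
is lower than $v$ and the other three neighbours are higher. Then the western, northern and
southern neighbours of the eastern neighbour are higher than it, and we can iterate. Hence, if
the cube directly above $h$ at $v$ is free, it is the top of a unique tower that can be added
to $h$, and this is a proper $\dw$--tower. By symmetry, the moves that start at $h$ correspond,
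via their tops, to the sites $v$ with $h(v)<h^+(v)$ and at least three higher neighbours.
Likewise, the moves that end at $h$ correspond, via their bottoms, to the sites $v$ with
$h(v)>h^-(v)$ and at least three lower neighbours.

\medskip

Let $p(T)$ be the number of moves with tower $T$, divided by $|\Omega|$. This is the
probability that $T$ can be added, and also the probability that it can be removed. Clearly
$p(T')\ge p(T)$ for towers $T'\subseteq T$. The following lemma shows that likely towers cannot
form a bend. Its proof adapts the martingale argument of Cohn, Elkies and Propp \cite{cohn}.

\begin{lem}
\label{bend}
Let $u\ne u'$ and $K\ge1$, and let $T=\{c-Ku,\ldots,c\}$ and $T'=\{c,\ldots,c+Ku'\}$ be towers.
Then $\min(p(T),p(T'))\le e^{1-K/2}$.
\end{lem}

{\it Proof.} Put $w=u+u'$ and $Z_i(h)=\sup\{j: c-iu+jw\in h\}$. Then
$Z_i\le Z_{i+1}\le Z_i+1$. If $T$ can be removed from $h$, then $c\in h$ and
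$c-Ku+u'\notin h$, so that $Z_0=Z_K=0$. If $T'$ can be added to $h$, then $c\notin h$ and
$c+Ku'-u\in h$, so that $Z_0=-1$ and $Z_K=K-1$.

Let $i\ge0$, prescribe finite values of $Z_0,\ldots,Z_{i-1}$, and let $\Omega'$ and $\Omega''$
be the subsets of $\Omega$ on which in addition $Z_i=x$ and $Z_i=x+1$, respectively. Suppose that
$h'\in\Omega'$ and $h''\in\Omega''$. Since $h'\subseteq h'+w$ and $h''-w\subseteq h''$, we have
$$
h'\cap h'',\ \ h'\cup(h''-w)\in\Omega'\qquad\text{and}\qquad
h'\cup h'',\ \ (h'+w)\cap h''\in\Omega''.
$$
We apply Holley's inequality to $(\Omega',\Omega'')$ and to $(\Omega'',\Omega'+w)$ and obtain
$0\le\Ex[Z_K\mid\Omega'']-\Ex[Z_K\mid\Omega']\le1$. Thus, given a finite value of $Z_0$, each of
the $K$ increments of the martingale $\Ex[Z_K\mid Z_0,\ldots,Z_i]$ has a conditional range of
length at most $1$. By the Azuma--Hoeffding inequality, a deviation of $Z_K$ from
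$\Ex[Z_K\mid Z_0]$ by at least $(K-1)/2$ to a given side has probability at most
$e^{-(K-1)^2/(2K)}\le e^{1-K/2}$. We may assume that $p(T),p(T')>0$. As
$\Ex[Z_K\mid Z_0=-1]\le\Ex[Z_K\mid Z_0=0]$, the first of these means is at most $(K-1)/2$ or the
second is at least $(K-1)/2$, and the assertion follows. \qed

\medskip

From now on $K=\lceil200\log L\rceil$ and $\varepsilon=e^{1-K/2}\le3L^{-100}$. A tower is
{\it typical} if $p(T)>\varepsilon$. Let $A_u$ be the set of cubes that are the top or the bottom
of a typical $u$--tower with $K+1$ cubes. Let $D_u\subseteq A_u$ be the set of cubes that are the
top of one such tower and the bottom of another. We record three facts, the first of which is
Lemma~\ref{bend}.
\begin{itemize}
\item[(T1)] $D_u\cap A_{u'}=\emptyset$ if $u\ne u'$.
\item[(T2)] All cubes of a typical $u$--tower, except possibly the first $K$ and the last $K$, lie
in $D_u$.
\item[(T3)] The sum of $p(T)$ over all towers that are not typical is at most $4L^4\varepsilon$.
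\end{itemize}

\section{The upper bound for monotone triangles}
\label{upper}

We may assume that $k_1=1$ and $k_n=L$. Given a monotone triangle, we set
\begin{equation}
\label{height}
h(x,y)=x+y-2\,\#\{j: a_{y,j}\le x\}\qquad(0\le x\le L,\ 0\le y\le n),
\end{equation}
where row $0$ is empty. The horizontal increments of $h$ are $\pm1$ because the rows increase
strictly, and the vertical increments are $\pm1$ because they interlace. The values on the boundary
of the rectangle depend only on the bottom row, and every height function on the rectangle with
these boundary values arises from exactly one triangle. We extend $h$ to $\mathbb Z^2$ by
$h(v)=h(\bar v)+\|v-\bar v\|_1$, where $\bar v$ is the site of the rectangle closest to $v$. As
$n\le L$, this identifies the triangles with an interval of width $L$. A flip at the site $(x,y)$
moves an entry of row $y$ between $x$ and $x+1$. Therefore Theorem~\ref{triangles} and the upper
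bound in Theorem~\ref{asm} follow from Theorem~\ref{main}.

\medskip

Upper and lower bounds on individual entries amount to a change of $h^-$ and $h^+$. Thus the same
estimate holds, for instance, for Gog trapezoids and for every interval in the lattice of alternating
sign matrices.

\medskip

We note two consequences. At time $t$, the total variation distance to the uniform distribution is at
most $|\Omega|^{1/2}e^{-t/\trel}$, and $|\Omega|\le2^{nL}$. This gives the bound on the mixing time that
was stated in the introduction. Secondly, we may apply \eqref{poincare} to the sum of all entries, whose
generating function is asked for in \cite[Section~6]{fischer2}. It shows that this statistic has variance
at most $Cn^2L^2(\log L)^{13}$ for every bottom row.

\section{The lower bound for alternating sign matrices}
\label{lower}

Here $L=n$, and we may assume that $n$ is large. We use the height function \eqref{height}. Among the $n$
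unit squares between the rows $y-1$ and $y$, let $a_y$ be the number of those whose southwest and northeast
corners have different heights, and let $b_y$ be the number of those whose other two corners have different
heights. The remaining $\nu_y$ squares are the non-zero entries in row $y$ of the matrix, so
$1\le\nu_y\le2y-1$. We put $d_y=a_y-b_y$ and $\delta_y=d_y-d_{y+1}$.

\medskip

Let $\rho(t)=\sin(\pi/3+t)/\sin(\pi/3)$. By the Yang--Baxter equation, the partition function
$\sum_h\prod_y\rho(t_y)^{a_y}\rho(-t_y)^{b_y}$ is symmetric in $t_1,\ldots,t_n$, see \cite{kuperberg}. We
have $\log\rho(t)=t/\sqrt3-2t^2/3+O(t^3)$. Taking second derivatives at $0$, we see that
$\Ex[d_y^2+4\nu_y]$ does not depend on $y$ and that $\Ex[d_yd_{y'}]$ is the same for all $y\ne y'$. Hence,
with $\sigma=\Ex d_1^2+4-\Ex[d_1d_2]$,
\begin{equation}
\label{exchange}
\Ex\Bigl(\sum_y\lambda_yd_y\Bigr)^2=\sum_y\lambda_y^2\,(\sigma-4\Ex\nu_y)
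\qquad\text{whenever }\sum_y\lambda_y=0.
\end{equation}

We claim that $\sigma$ is of order $n$. By the refined alternating sign matrix theorem \cite{zeilberger}, the
top entry is $i$ with probability proportional to $\binom{n+i-2}{n-1}\binom{2n-i-1}{n-1}$. In this case
$|d_1|=|2i-n-1|$, and so $\Ex d_2^2\le\Ex d_1^2=(n-1)(3n-1)/(2n+1)$. This gives $\sigma\le3n+4$. On the other
hand, the number of alternating sign matrices grows exponentially in $n^2$. Counting matrices with few non-zero
entries, we find that at least half of the alternating sign matrices have $c_1n^2$ or more non-zero entries. As
\eqref{exchange} is non-negative, it follows that $\sigma\ge2\max_y\Ex\nu_y\ge c_1n$. In particular,
\begin{equation}
\label{deltalow}
\Ex\delta_y^2\ge2c_1n-16y.
\end{equation}

A unit square contributes to $d_y$ the increment along either of its horizontal sides times the mean of the
increments along its vertical sides. Therefore, for $1\le y<n$,
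$$
\delta_y=\sum_{x=1}^{n-1}\frac{h(x+1,y)-h(x-1,y)}2\,\bigl(2h(x,y)-h(x,y-1)-h(x,y+1)\bigr).
$$
The non-zero terms are $\pm2$. They correspond to the moves with a proper $\de$--tower or $\dw$--tower in row $y$
that start or end at $h$. (Such a tower cannot run into the side of the square, because $h$ is monotone along the
side.) Consequently, for every function $g$,
\begin{equation}
\label{parts}
\Ex[\delta_y\,g]=\frac2{|\Omega|}\sum_m\pm\nabla_mg,
\end{equation}
where the sum is over all these moves in row $y$, with the sign $+$ for $\de$ and $-$ for $\dw$. In particular
$\Ex\delta_y=0$. Let $\mu_y=\sum_T|T|\,p(T)$, summed over the same towers. A flip changes $\delta_y$ by at most $4$,
so the choice $g=\delta_y$ gives $\Ex\delta_y^2\le8\mu_y$.

\medskip

Now let $r=\lfloor c_2n/K^2\rfloor$ with a small $c_2$. Let $g(h)=|h\cap D_\de|-|h\cap D_\dw|$, where only cubes in
the rows $1,\ldots,r$ are counted. By (T1) and (T2), a typical tower in these rows has $\pm\nabla_mg\ge|T|-4K$. Row
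$y$ has at most $y$ interior local minima, and so at most $16Ky$ horizontal towers with fewer than $8K$ cubes can be
added in it. Thus \eqref{parts}, (T3) and \eqref{deltalow} give, for $y\le r$,
$$
\Ex[\delta_y\,g]\ge\sum_T(2|T|-8K)\,p(T)-1\ge\mu_y-128K^2y-1\ge c_3n.
$$
The function $Y=\sum_{y=1}^r\min(y,r+1-y)\,\delta_y$ has mean zero and $\Ex[Yg]\ge c_3nr^2/4$, while
$\Ex Y^2\le(r+1)\sigma$ by \eqref{exchange}. The Cauchy--Schwarz inequality yields $\Var g\ge c_4nr^3$. Since
$\Di(g)\le1+2+\cdots+r\le r^2$, we obtain $\trel\ge c_4nr$. This completes the proof of Theorem~\ref{asm}.

\section{Proof of Theorem~\ref{main}}
\label{proof}

An interval of width $L$ also has every larger width, so we may assume that $L$ is large. We begin with the dynamics
that omits the direction $\de$. The {\it weight} of a move, or of its tower, is
$$
\theta_m=\begin{cases}
2&\text{for $\dw$--towers, including single cubes,}\\
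1&\text{for proper $\dn$--towers and proper $\ds$--towers,}\\
0&\text{for proper $\de$--towers.}
\end{cases}
$$
Moves of weight zero are disregarded. A subtower has at least the weight of the tower. Let $\beta(h)$ be the total
weight of the moves that start at $h$ minus the total weight of those that end at $h$. For a site $v$ we define
\begin{multline*}
\gamma_\dn(v)=[\text{the western and northern neighbours are higher than $v$}]\\
-[\text{the eastern and southern neighbours are lower than $v$}],
\end{multline*}
where a bracket is $1$ if its content holds and $0$ otherwise. We define $\gamma_\ds(v)$ by exchanging north and south.
The first lemma of this section is the conservation law.

\begin{lem}
\label{conservation}
Let $m$ be a move from $h$ to $h'$. Then $\beta(h)-\beta(h')$ is the number $\kappa_m$ of pairs $(v,\ell)$,
$\ell\in\{\dn,\ds\}$, such that $v$ is not a site of the tower and either $\gamma_\ell(v)$ changes from $0$ to $1$ and
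$h(v)=h^+(v)$, or $\gamma_\ell(v)$ changes from $-1$ to $0$ and $h(v)=h^-(v)$. In particular, $\beta$ is decreasing.
\end{lem}

{\it Proof.} Replace $\gamma_\ell(v)$ by $0$ if it is $1$ and $h(v)=h^+(v)$, or if it is $-1$ and $h(v)=h^-(v)$, and call
the result $\gamma^*_\ell(v)$. By the local description of moves, $\sum_v\gamma^*_\ell(v)$ is the number of towers of
direction $\dw$ or $\ell$ that can be added, minus the number of those that can be removed. Hence
$\beta=\sum_{v,\ell}\gamma^*_\ell(v)$.

If we add a single cube at $v$, then $\gamma_\dn(v)$ drops by $2$. The value of $\gamma_\dn$ grows by $1$ at exactly one
of the eastern and northern neighbours of $v$, depending on the height at $v+(1,1)$. It also grows by $1$ at exactly one
of the western and southern neighbours, depending on the height at $v-(1,1)$. Thus the changes of $\gamma_\dn$ add up to
zero under every move, and the same is true for $\gamma_\ds$. At the sites of the tower, $\gamma^*_\ell=\gamma_\ell$
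before and after the move. At every other site $\gamma_\ell$ grows by $0$ or $1$, and $\gamma^*_\ell$ grows by the same
amount, except that it stays zero for the pairs counted by $\kappa_m$. \qed

\medskip

Fix a function $\psi$ on $\Omega$ and a number $t\ge0$. For a move $m$ with tower $T$ we put
$$
F_m=\frac{\nabla_m\psi}{|T|},\qquad X_m=\max(F_m-t,0).
$$
Furthermore, we set
$$
\mathcal T\psi(h)=\sum_{m\text{ starts at }h}\theta_mF_m-\sum_{m\text{ ends at }h}\theta_mF_m,
\qquad
\mathcal B=-\sum_m\theta_mX_m\nabla_m(\mathcal T\psi).
$$
We bound $\mathcal B$ from below by a discrete Bochner formula in the spirit of \cite{boudou}. This requires a
classification of pairs of moves. Two moves are {\it consecutive} if one starts where the other ends. If two moves have
the same start and their towers intersect, then the towers have the same bottom. Hence every pair of distinct moves with
a common start or a common end belongs to exactly one of the following {\it cells}. Each cell also {\it uses} certain
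consecutive pairs.
\begin{itemize}
\item A {\it square} consists of moves $p,q$ with the same start and disjoint towers, and of the moves $p'$ and $q'$
that add the tower of $p$ after $q$ and the tower of $q$ after $p$. The pairs $\{p,q\}$ and $\{p',q'\}$ belong to it. It
uses $\{p,q'\}$ and $\{q,p'\}$, each with weight $\theta_p\theta_q$.
\item A {\it splitting} is a decomposition of a move $m$ into consecutive moves $m_1,m_2$. The pairs $\{m,m_1\}$ and
$\{m,m_2\}$ belong to it. It uses $\{m_1,m_2\}$ with weight $\theta_m\max(\theta_{m_1},\theta_{m_2})$.
\item A {\it hook} consists of moves $p,q$ with the same start whose towers are proper and have the same bottom but
different directions. Here $p'$ adds the rest of the tower of $p$ after $q$, and $q'$ adds the rest of the tower of $q$
after $p$. The pair $\{p,q\}$ belongs to it. It uses $\{p,q'\}$ and $\{q,p'\}$, each with weight $\theta_p\theta_q$.
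\item An {\it inverted hook} is defined in the same way, with a common end and a common top.
\end{itemize}

A consecutive pair, with towers $T_1$ and $T_2$ in this order, is used by at most one cell. Indeed, it is used by a square
if and only if $T_2$ can be added first. Otherwise, if it is used, there is a tower $T^*$ of positive weight from the bottom
of $T_1$ to the top of $T_2$, and
\begin{equation}
\label{star}
T^*=\begin{cases}
T_1\cup T_2&\text{for a splitting,}\\
\{\text{bottom of }T_1\}\cup T_2,\ \ T_1\text{ proper,}&\text{for a hook,}\\
T_1\cup\{\text{top of }T_2\},\ \ T_2\text{ proper,}&\text{for an inverted hook.}
\end{cases}
\end{equation}
These possibilities exclude each other and determine the cell. The weight with which a consecutive pair $\{m,m'\}$ is used
is at most $\theta_m\theta_{m'}$. We call the pair a {\it link} if it is unused or used with weight at most
$\theta_m\theta_{m'}-1$. The pair $\{p',q'\}$ of a hook or an inverted hook is also called a link.

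\begin{lem}
\label{bochner}
We have
$$
\mathcal B\ge\sum_m\kappa_mX_m^2+\frac12\sum_{\text{links }\{m,m'\}}(X_m-X_{m'})^2.
$$
\end{lem}

{\it Proof.} Let $Q(m,m')=(X_m-X_{m'})(F_m-F_{m'})\ge(X_m-X_{m'})^2$. For fixed $h$, put $w_m=\theta_m$ if $m$ starts at $h$,
$w_m=-\theta_m$ if $m$ ends at $h$, and $w_m=0$ otherwise. Then $\mathcal B$ is the sum over all $h$ of
$$
\Bigl(\sum_mw_mX_m\Bigr)\Bigl(\sum_mw_mF_m\Bigr)
=\beta(h)\sum_mw_mX_mF_m-\sum_{\{m,m'\}}w_mw_{m'}Q(m,m').
$$
By Lemma~\ref{conservation}, the first terms add up to $\sum_m\theta_m\kappa_mX_mF_m\ge\sum_m\kappa_mX_m^2$. In the second
terms, $\theta_m\theta_{m'}Q(m,m')$ appears with the sign $+$ for consecutive pairs and with the sign $-$ for pairs with a
common start or end. We give to each cell its negative terms and the part of the positive terms that it uses. What is left
over accounts for the consecutive links. It remains to bound the contribution of each cell.

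In a splitting, $F_m$ lies between $F_{m_1}$ and $F_{m_2}$. Hence $Q(m,m_1)+Q(m,m_2)\le Q(m_1,m_2)$, and the contribution is
non-negative. For the other cells we put $\xi=F_{p'}-F_p$ and $\eta=F_{q'}-F_q$ and use the identity
\begin{equation}
\label{four}
Q(p,q')+Q(q,p')-Q(p,q)=Q(p',q')+(X_{p'}-X_p)\,\eta+(X_{q'}-X_q)\,\xi.
\end{equation}
The last two terms are non-negative if $\xi\eta\ge0$. In a square with towers of $k$ and $l$ cubes we have $k\xi=l\eta$, so
its contribution is non-negative.

For a hook or an inverted hook we have to show that \eqref{four} is at least $Q(p',q')/2$. By symmetry we may assume that
$\xi>0>\eta$. If the towers of $p$ and $q$ have $k+1$ and $l+1$ cubes, then $(k+1)F_p+lF_{q'}=(l+1)F_q+kF_{p'}$, that is
$F_p-F_q=k\xi-l\eta$. Therefore $F_{p'}>F_p>F_q>F_{q'}$ and $F_{p'}-F_{q'}=(k+1)\xi+(l+1)|\eta|\ge2\max(\xi,|\eta|)$. It follows
that the last two terms of \eqref{four} add up to at least $-Q(p',q')/2$. \qed

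\medskip

Next we arrange the links into disjoint paths that travel east.

\begin{lem}
\label{paths}
We have $\sum_eX_e^2\le CL^2\,\mathcal B$, where the sum is over all flips.
\end{lem}

{\it Proof.} A {\it marked move} consists of a move $m$ from $h$ to $h'$, a cube $c=(v,z)$ of its tower $T$, and a label
$\ell\in\{\dn,\ds\}$ such that $T$ is a $\dw$--tower or an $\ell$--tower. We describe everything for the label $\dn$. The
definitions for $\ds$ are obtained by exchanging north and south.

Write $h_{i,j}=h(v+(i,j))-z$. We exclude the marked moves for which $T$ is a proper $\dw$--tower, $h_{1,1}=-1$ and
$h_{-1,1}=1$. For the remaining ones, $h_{1,1}=-1$ implies that $c$ is the top of $T$, and $h_{1,1}=1$ implies that $c$ is the
bottom of $T$ or that $T$ is a proper $\dn$--tower. We define a {\it successor} $(\tilde m,\tilde c)$ as follows.
\begin{enumerate}
\item Let $h_{1,1}=1$ and $(h_{1,-1},h_{2,0})\ne(-1,-1)$. Then $\tilde m$ starts at $h'$ and has the top $c+\de$, and
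$\tilde c=(\text{bottom of }T)+\de$.
\item Let $h_{1,1}=1$ and $h_{1,-1}=h_{2,0}=-1$, and let $T$ be a proper $\dn$--tower. Then $\tilde m$ ends at $h$ and has the
bottom $c-\dw$, and $\tilde c=(\text{top of }T)-\dw$.
\item Let $h_{1,1}=1$ and $h_{1,-1}=h_{2,0}=-1$, and let $T$ be a $\dw$--tower. Consider the proper $\dn$--tower with bottom
$c-\dw$ that can be removed from $h$. Then $\tilde m$ ends at $h'$ and adds this tower without its bottom, and
$\tilde c=c-\dw+\dn$.
\item Let $h_{1,1}=-1$ and $(h_{-1,1},h_{0,2})\ne(1,1)$. Then $\tilde m$ ends at $h$ and has the bottom $\tilde c=c-\ds$.
\item Let $h_{1,1}=-1$ and $h_{-1,1}=h_{0,2}=1$, so that $T$ is an $\dn$--tower. Consider the proper $\dw$--tower with top
$c+\dn$ that can be added to $h'$. Then $\tilde m$ starts at $h$ and adds this tower without its top, and $\tilde c=c+\dn-\dw$.
\end{enumerate}
The successor gets the other label if its tower is a $\dw$--tower (possibly a single cube), and it keeps the label otherwise.

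Let $v'=v+(1,0)$ in (1)--(3) and $v'=v+(0,1)$ in (4) and (5). Under $m$, the value $\gamma_\dn(v')$ changes from $0$ to $1$ in
(1) and (5), and from $-1$ to $0$ in the other cases. Thus the required tower exists and has direction $\dw$ or $\dn$, unless
$(v',\dn)$ is counted by $\kappa_m$. In the latter event there is no successor, and we call the marked move {\it terminal}.
Different marks give different $v'$, so at most $\kappa_m$ markings of $m$ are terminal. In (1) and (2) the new tower does
contain $\tilde c$, since the heights in the column to the east of an $\dn$--tower increase northwards along it.

\smallskip

{\it The successor map is injective.} Let $\tilde h_{i,j}$ be defined from $(\tilde m,\tilde c)$ in the same way as $h_{i,j}$
is defined from $(m,c)$. Reading off the heights around $T$, we find
$$
\begin{array}{c|c|l}
\text{case}&\tilde h_{-1,-1}&\\ \hline
(1)&-1&(\tilde h_{-1,1},\tilde h_{-2,0})\ne(1,1)\\
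(2)&-1&\tilde h_{-1,1}=\tilde h_{-2,0}=1,\ \text{$\tilde m$ has a proper $\dn$--tower}\\
(5)&-1&\tilde h_{-1,1}=\tilde h_{-2,0}=1,\ \text{$\tilde m$ has a $\dw$--tower}\\
(4)&1&(\tilde h_{1,-1},\tilde h_{0,-2})\ne(-1,-1)\\
(3)&1&\tilde h_{1,-1}=\tilde h_{0,-2}=-1.
\end{array}
$$
Hence the successor determines the old label and the case. In each case it also determines $c$, and either the start and the
top of $m$ or the end and the bottom of $m$.

\smallskip

{\it A successor is never excluded.} An excluded successor would have the label $\ds$, a proper $\dw$--tower,
$\tilde h_{1,-1}=-1$ and $\tilde h_{-1,-1}=1$. Since (3) produces an $\dn$--tower, the table leaves only (4). There
$\tilde h_{1,-1}=-1$ means that $T$ is a proper $\dw$--tower. But then $h_{-1,1}=-1$, and the tower of $\tilde m$ is not a proper
$\dw$--tower.

\smallskip

{\it Case (4) does not occur twice in succession.} If (4) produces a proper $\dn$--tower, this is marked at its bottom, and so
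$\tilde h_{1,1}=1$. Otherwise the new label is $\ds$, and case (4) for this label requires $\tilde h_{1,-1}=-1$ and
$(\tilde h_{-1,-1},\tilde h_{0,-2})\ne(1,1)$. This contradicts the table.

\smallskip

{\it The pair $\{m,\tilde m\}$ is a link.} In (3) it is the pair $\{p',q'\}$ of a hook with bottom $c-\dw$, and in (5) that of an
inverted hook with top $c+\dn$. In the other cases it is a consecutive pair whose second tower cannot be added first, and we
consult \eqref{star}. In (1), the top and the bottom of $T^*$ would differ by $\de+j\dn$ with $j\ge0$, which is impossible for a
tower of positive weight. In (2), $T_1$ and $T_2$ are proper $\dn$--towers in different columns, so none of the three sets is a
tower. In (4), if the pair is used at all, then $T^*=\{c-\ds,c\}$. This tower has weight $1$ while a single cube has weight $2$, so
only half of $\theta_m\theta_{\tilde m}$ is used.

\smallskip

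The mark moves one column to the east in every case but (4), where it stays in its column. Thus the marked moves fall into disjoint
paths with at most $2L$ members, each of which ends in a terminal marked move. Along such a path $m_1,\ldots,m_k$ the
Cauchy--Schwarz inequality gives
$$
\sum_{i=1}^kX_{m_i}^2\le4L^2\Bigl(X_{m_k}^2+\sum_{i=1}^{k-1}(X_{m_i}-X_{m_{i+1}})^2\Bigr).
$$
Every flip occurs in some path. Every link occurs a bounded number of times, since $m$, $\tilde m$, the label and the case determine
$c$. We sum over all paths and apply Lemma~\ref{bochner}. \qed

\medskip

By symmetry, Lemmas~\ref{conservation} and \ref{paths} hold with any direction $u$ omitted in place of $\de$. We apply them to
parts of $\Omega$. For a set $B$ of free cubes, a {\it $B$--fibre} is a class of elements of $\Omega$ that agree outside $B$. Each
fibre is an interval of width $L$, and the moves within fibres are the moves with $T\subseteq B$. We write $\Ex_B$ for averaging over
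fibres. By Holley's inequality, $\Ex_Bg$ is increasing if $g$ is. Define
$$
I(g)=\frac1{|\Omega|}\sum_e\nabla_eg,\qquad
J_{B,u}(g)=\frac1{|\Omega|}\sum_{m:\,T\subseteq B}\theta_m\nabla_mg,
$$
where the weights are those that omit $u$. We have $J_{B,u}(g)=-\Ex[g\beta]$, with $\beta$ computed within each $B$--fibre.
Lemma~\ref{conservation} and the FKG inequality on the $A$--fibres therefore imply
\begin{equation}
\label{sweep}
J_{B,u}(\Ex_Ag)\le J_{B,u}(g)\qquad\text{for $A\subseteq B$ and increasing $g$.}
\end{equation}
For a set $U$ of free cubes let $V_U(h)=|h\cap U|$, and let $V(h)$ be the number of all free cubes in $h$. In the next two lemmas,
typical towers and the sets $A_u$, $D_u$ refer to $\Omega$ and not to a fibre.

\begin{lem}
\label{onedirection}
Suppose that $U\subseteq B$ is disjoint from $D_{u'}$ for the three directions $u'\ne u$. Then every increasing
$g:\Omega\to[0,1]$ satisfies
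$$\Ex[(g-\Ex_Bg)\,V_U]\le CL^2K^4J_{B,u}(g)+CL^{-40}.$$
\end{lem}

{\it Proof.} All moves in this proof lie within $B$--fibres. On each fibre $\mathcal T$ is the Laplacian of a connected weighted
graph, so there is a $\psi$ with $-\mathcal T\psi=V_U-\Ex_BV_U$. For every $t\ge0$,
\begin{equation}
\label{dual}
\Ex[(g-\Ex_Bg)V_U]=\frac1{|\Omega|}\sum_m\theta_mF_m\nabla_mg
\le t\,J_{B,u}(g)+\frac2{|\Omega|}\sum_mX_m.
\end{equation}
We use De Giorgi's truncation method to show that the last term is negligible for some $t\le CL^2K^4$. For functions on flips put
$\langle X,Y\rangle=|\Omega|^{-1}\sum_eX_eY_e$, and let $a(t)=\langle X,X\rangle$. By convexity,
$X_m\le|T|^{-1}\sum_{e\in m}X_e$. Since $-\nabla_m(\mathcal T\psi)=|T\cap U|$, Lemma~\ref{paths}, summed over all fibres, gives
\begin{equation}
\label{energy}
a(t)\le C_1L^2\langle\omega,X\rangle,\qquad\omega_e=\sum_{m\ni e}\frac{|T\cap U|}{|T|}.
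\end{equation}
A flip lies in at most $3L^2$ moves. Hence $\omega_e\le3L^2$ and $a(0)\le CL^{10}$. Write $\omega=\omega'+\omega''$, where $\omega'$
is the contribution of the typical towers. By (T3), $\langle\omega'',\omega''\rangle\le12L^7\varepsilon$.

We claim that $\omega'_e\le CK^3$. Let $c$ be the cube of $e$ and let $u'\ne u$. A $u'$--tower through $c$ that meets $U$ contains
one of the (at most two) cubes of $U$ that are closest to $c$ on either side of the line $c+\mathbb Zu'$. If the tower is typical,
then by (T2) all its cubes in $U$ are among the first $K$ or the last $K$. Thus $|T\cap U|\le2K$, and there are at most $4K$ such
towers of each length $k$. The claim follows by summing $8K^2/k$ over $k\le L$.

Let $s>0$ and $t\ge s$. We have $\max(F_e-t,0)\le\max(F_e-t+s,0)^2/s$, so \eqref{energy} yields
$$
a(t)\le\frac{C_2L^2K^3}{s}\,a(t-s)+\frac12\,a(t)+CL^{11}\varepsilon.
$$
With $s=4C_2L^2K^3$ this becomes $a(t)\le a(t-s)/2+CL^{11}\varepsilon$, and therefore $a(Ks)\le CL^{-89}$. For $t=Ks$, the last term
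in \eqref{dual} is at most $6L^3\sqrt{a(t)}\le CL^{-40}$. \qed

\medskip

Now we combine the four directions and get rid of the towers.

\begin{lem}
\label{glue}
Every increasing $g:\Omega\to[0,1]$ satisfies
$$\Cov(g,V)\le CL^2K^{12}I(g)+CL^{-40}.$$
\end{lem}

{\it Proof.} Order the directions as $u_1,u_2,u_3,u_4$, and let $U$ be the set of free cubes outside
$D_{u_1}\cup D_{u_2}\cup D_{u_3}$. By (T1), the four sets $U$ that arise in this way cover the free cubes. By the FKG inequality, it
therefore suffices to bound $\Cov(g,V_U)$.

Let $B_0=\emptyset$, let $B_i=A_{u_1}\cup\cdots\cup A_{u_i}$ for $1\le i\le3$, and let $B_4$ be the set of all free cubes. Put
$g_i=\Ex_{B_i}g$. By (T1) and the choice of $U$, the set $U\cap B_i$ avoids $D_{u'}$ for all $u'\ne u_i$. Hence, by
Lemma~\ref{onedirection},
\begin{equation}
\label{telescope}
\Cov(g,V_U)=\sum_{i=1}^4\Ex[(g_{i-1}-g_i)V_{U\cap B_i}]
\le CL^2K^4\sum_{i=1}^4J_{B_i,u_i}(g_{i-1})+CL^{-40}.
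\end{equation}

Let $P_0$ and $P_1$ be the sets of free cubes of even and of odd level. We claim that, for $r=0,1$,
\begin{equation}
\label{short}
J_{B_i,u_i}(g_{i-1})\le J_{B_i\cup P_r,u_i}(g_{i-1})\le CK^2I(g_{i-1})+8L^4\varepsilon.
\end{equation}
The first inequality is obvious. By (T3), the towers that are not typical contribute at most $8L^4\varepsilon$. For the others we write
$\nabla_m=\sum_{e\in m}\nabla_e$. A flip $e$ with $\nabla_eg_{i-1}\ne0$ has its cube $c$ outside $B_{i-1}$. We have to show that, for
$j\ne i$, this cube lies in at most $CK^2$ typical $u_j$--towers contained in $B_i\cup P_r$. If $j<i$, then $c\notin A_{u_j}$, and so
such a tower has fewer than $K$ cubes on either side of $c$. If $j>i$, then $D_{u_j}$ is disjoint from $B_i$. By (T2), all cubes of the
tower but the first $K$ and the last $K$ lie in $P_r$. As successive cubes have levels of different parity, the tower has at most $2K+1$
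cubes. This proves \eqref{short}.

Every flip has its cube in $P_0$ or in $P_1$. Thus \eqref{sweep} and \eqref{short} give
$$
I(g_i)\le\sum_{r=0}^1J_{B_i\cup P_r,u_i}(g_i)\le\sum_{r=0}^1J_{B_i\cup P_r,u_i}(g_{i-1})
\le CK^2I(g_{i-1})+16L^4\varepsilon.
$$
We use this at most three times and then \eqref{short} once more. It follows that
$J_{B_i,u_i}(g_{i-1})\le CK^8(I(g)+L^4\varepsilon)$ for all $i$, which we insert in \eqref{telescope}. \qed

\medskip

This implies a Poincar\'e inequality with an additive error.

\begin{lem}
\label{weak}
There is a number $\tau\le CL^2K^{13}$ such that $\Var g\le\tau\,\Di(g)+1/400$ for every interval $\Omega$ of width $L$ and every
increasing $g:\Omega\to[0,1]$.
\end{lem}

{\it Proof.} Let $(S_t)$ be the semigroup of the flip dynamics and $g_t=S_tg$. The dynamics is realized by attempting to raise and to lower
each site at rate $1$, and these attempts preserve the order. Hence $g_t$ is increasing. By Lemma~\ref{glue},
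$$
\frac{d}{dt}\Cov(g_t,V)=-I(g_t)\le-\frac{\Cov(g_t,V)-CL^{-40}}{C_3L^2K^{12}}.
$$
Since $\Cov(g,V)\le L^3$ and $L$ is large, we have $\Cov(g_t,V)\le1/400$ at $t=C_3L^2K^{13}$. The function $V-g_t$ is increasing, so
$\Var g_t\le\Cov(g_t,V)$ by the FKG inequality. Finally, $\Var g-\Var g_t=2\int_0^t\Di(g_s)\,ds\le2t\,\Di(g)$. \qed

\medskip

It remains to remove the error, and this is possible because Lemma~\ref{weak} holds for all intervals. We need a theorem of Linial and Saks
\cite{linial}: every finite non-empty poset has an element that lies in a fraction between $\delta$ and $1-\delta$ of its order ideals, where
$\delta=(3-\log_25)/4>1/6$. We apply it to the poset of free cubes. Thus every interval with at least two elements splits into two intervals,
each of which contains at least a sixth of its elements.

\begin{lem}
\label{stopping}
If $g:\Omega\to[0,1]$ is increasing and $\mathbb P(g=0)\ge1/2$, then
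$$\mathbb P(g=1)\le\frac{3}{25}\,\mathbb P(g>0)+4\tau\,\Di(g).$$
\end{lem}

{\it Proof.} Consider an interval $\Omega'\subseteq\Omega$, with uniform distribution $\mathbb P'$ and Dirichlet form $\Di'$, such that
$\mathbb P'(g=1)>1/100$. If $\mathbb P'(g=0)\ge1/2$, then the variance of $g$ on $\Omega'$ is at least $\mathbb P'(g=1)/2$, and
Lemma~\ref{weak} gives $\mathbb P'(g=1)\le4\tau\,\Di'(g)$. This settles the case $\mathbb P(g=1)>1/100$.

Otherwise we split $\Omega$ repeatedly. We stop at a part $\Omega'$ as soon as $\mathbb P'(g=1)>1/100$, and we discard parts on which $g$ never
equals $1$. The parts at which we stop are disjoint, cover $\{g=1\}$ and satisfy $\mathbb P'(g=1)\le6/100$. On each of them, either
$\mathbb P'(g=0)\ge1/2$ and the bound above applies, or $\mathbb P'(g=1)\le\frac3{25}\mathbb P'(g>0)$. We multiply by $|\Omega'|/|\Omega|$ and
add up. \qed

\medskip

Now let $f$ be an increasing function with median $0$, and let $f_+=\max(f,0)$. For $j\in\mathbb Z$ put $g_j=\min(1,\max(2^{-j}f-1,0))$. These
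functions are increasing and $\sum_j2^jg_j=f_+$, so $\sum_j4^j\Di(g_j)\le\Di(f)$. By Lemma~\ref{stopping}, the finite quantity
$\Sigma=\sum_j4^j\,\mathbb P(f\ge2^j)$ satisfies
$$
\Sigma=\sum_j4^{j+1}\,\mathbb P(g_j=1)\le\frac{12}{25}\,\Sigma+16\tau\,\Di(f).
$$
Hence $\Ex f_+^2\le4\Sigma\le128\tau\,\Di(f)$. The negative part of $f$ is treated in the same way after replacing every $h$ by $-h$. Thus
$\Var f\le256\tau\,\Di(f)$ for all increasing $f$.

\medskip

Finally, we recall the argument of \cite{nacu} that the spectral gap has an increasing eigenfunction. Let $\phi$ be any eigenfunction for the gap.
For a suitable large $M$, the function $f=\phi+M(V-\Ex V)$ is increasing and has a non-zero projection onto the eigenspace. This projection is
$\lim_{t\to\infty}e^{t/\trel}S_tf$, and so it is increasing. Therefore $\trel\le256\tau$, and Theorem~\ref{main} is proved. \qed

\section{Remarks and further projects}
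\label{future}

The exponent $2$ in Theorem~\ref{main} cannot be lowered. This follows from Theorem~\ref{asm}, and it can already be seen from the bottom row $(1,L)$,
for which the dynamics is a simple random walk on $L$ points. We have made no attempt to optimize the power of the logarithm, and we expect that no
logarithm is needed in Theorems~\ref{triangles}--\ref{main}.

\medskip

The most natural next step is to show that the mixing time from the worst initial state is at most $L^{2+o(1)}$. For the hexagon, Aggarwal and
Toninelli \cite{aggarwal} compare the dynamics with tilings that are weighted by their volume. The corresponding weight for monotone triangles is $P$
raised to the sum of the entries, which is the weight discussed at the end of \cite{fischer2}. Lemma~\ref{conservation} does not carry over to $P\ne1$
as it stands, and it would be very useful to have a version of Lemma~\ref{glue} that is uniform in $P$.

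\medskip

A second project concerns the $Q$--enumeration in \cite[Theorem~1]{fischer2}, in which every $-1$ of the matrix has the weight $Q$. One expects
diffusive relaxation for $1\le Q<4$, and the FKG inequality is available in this range. What is missing is a substitute for the conservation law of
Lemma~\ref{conservation}.

\end{document}
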